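\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm}
\usepackage[noend]{algpseudocode}
\usepackage[a4paper]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\E}{\mathbb{E}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\ph}{\varphi}

\begin{document}

\title{Exact Simulation of the $\Phi^4_3$ Euclidean Quantum Field}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct an exact sampler for the $\Phi^4_3$ measure on the three-dimensional torus, at every positive coupling. It returns any finite set of Fourier coefficients of the continuum field, without cutoff bias, in expected time polynomial in the highest frequency. The same sample can later be extended to higher frequencies. The sampler is a conditional acceptance / rejection scheme that examines fine scales only when the decision is still in doubt. Its main ingredient is an explicit potential whose defect in the renormalization flow is nonnegative for every field, and very small for typical fields.
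\end{abstract}

\section{Introduction}

This paper extends exact simulation from diffusions to a renormalized random field. Its subject is the $\Phi^4_3$ measure, the basic example of an interacting Euclidean quantum field in three dimensions. The construction of this measure goes back to Glimm and Jaffe \cite{GJ} and Feldman \cite{F}; see also \cite{Ben,BFS,BG1,GH}. It is a law on distributions, defined through a limit in which the coefficients of the model diverge.

\medskip
\noindent\textbf{The measure as a limit of cutoffs.}
Let $\T=(\R/\Z)^3$, with frequencies $k\in2\pi\Z^3$. Fix $\lambda>0$, $m>0$ and $r\in\R$. Fix also a smooth nonincreasing function $\rho$ that equals $1$ on $[0,1/2]$ and $0$ on $[1,\infty)$. For $t\ge1$, let $E_t$ be the space of real trigonometric polynomials with frequencies $|k|\le t$. Let $\mu_t$ be the centered Gaussian law on $E_t$ with covariance kernel
\[
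C_t(x)=\sum_k\frac{\rho(|k|/t)}{m^2+|k|^2}\,e^{ik\cdot x}.
\]
With $\gamma_T=\int_\T C_T^3$, the model with cutoff $T$ is
\begin{equation}\label{cutoff}
\nu_T\propto e^{-V_T}\mu_T,\qquad V_T(\ph)=\int_\T(\lambda\ph^4+a_T\ph^2),\qquad a_T=r-6\lambda C_T(0)+48\lambda^2\gamma_T .
\end{equation}
The $\Phi^4_3$ measure $\nu$ is the limit of $\nu_T$ as $T\to\infty$. Tori of other side lengths reduce to this one by scaling.

The usual way to simulate $\nu$ is to fix a lattice or a cutoff and run a Markov chain. Lattice dynamics are known to converge to the continuum dynamics \cite{HM}, and in suitable regimes they mix at a rate uniform in the mesh \cite{BD}. Methods such as coupling from the past \cite{PW} address the bias from stopping a chain, but leave the bias from the cutoff. Recent schemes for related stochastic PDEs \cite{HHP,AGK} are approximate as well.

Exact methods that remove a continuum limit have been developed mainly for diffusions. Beskos and Roberts \cite{BR} treated scalar equations. Blanchet and Murthy \cite{BM} treated multidimensional reflected Brownian motion, and Blanchet and Zhang \cite{BZ} treated elliptic equations, in both cases with infinite expected cost. Blanchet, Jin and Liu \cite{BJL} recently obtained finite expected cost for elliptic diffusions in a fixed dimension. These methods do not apply to $\nu$. The number of variables in \eqref{cutoff} diverges, $V_T$ has no uniform lower bound, and $\nu$ is singular with respect to the free field \cite{BG2}. We know of no earlier exact sampler for $\nu$.

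\medskip
\noindent\textbf{Our contributions.}
We prove the following result. The model of computation is specified in Section \ref{overview}.

\begin{theorem}\label{main}
Let $\lambda>0$, $m>0$ and $r\in\R$. The measures $\nu_T$ converge weakly in $H^{-s}(\T)$, for every $s>1/2$, to a measure $\nu$, and the following hold.
\begin{itemize}
\item[1)] There is an algorithm that, given $R\ge1$, returns the Fourier coefficients $(\hat\ph(k))_{|k|\le R}$ with exactly their joint law under $\nu$. Its expected cost is $O(R^{44})$.
\item[2)] The run can be continued, as often as desired. Given $R'>R$, it returns the remaining coefficients with $|k|\le R'$ of the same field, at expected cost $O(R'^{\,44})$.
\end{itemize}
\end{theorem}

The existence of the limit is classical in substance. We prove it because the same estimates identify the law of the output.

Our acceptance test resembles the \emph{refine until accept / reject} principle of Blanchet and Murthy \cite{BM}. They condition on a finite amount of simulated information, and observe that a proposal can be accepted or rejected without evaluating its likelihood ratio. An approximation is refined only while the decision is uncertain. In their setting the window of uncertainty shrinks too slowly relative to the cost of refinement.

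Here the simulated information is the field up to frequency $t$. We make the window of order $t^{-50}$, while refining to frequency $t$ costs about $t^{43}$. High-order perturbation theory supplies the small window, but only for fields of typical size. To obtain a bound for all fields, we saturate the perturbative potential at a threshold that grows with $t$. Raising the threshold releases a positive part of the quartic energy, and this dominates the errors caused by the saturation.

Several ingredients are borrowed. The flow equation is Polchinski's \cite{P}, used in Wick-ordered form \cite{W} and expanded in trees as in \cite{BK}. Solving such a flow approximately and controlling the remainder probabilistically is the strategy of \cite{BG1,BG2,GM}. Using the positivity of $\ph^4$ to dispose of large fields is an old idea, found for example in \cite{Ben}. The random choice of a refinement level follows \cite{Mc,RG}. What we add is a potential whose defect has a nonnegative, rapidly decaying unbiased estimator (Lemma \ref{pot}), and the sampler built on it.

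The result is theoretical. We use $300$ orders of perturbation theory, and the constants are far too large for an implementation. We also make no claim about their dependence on the coupling or the volume.

\section{Overview of the sampling scheme}\label{overview}

We work with real numbers. Arithmetic, comparisons, integer parts, elementary functions, and uniform or normal draws have unit cost. So do evaluations of $\rho$ and its first seven derivatives. The algorithm has finitely many built-in constants, which depend only on $\lambda,m,r,\rho$ and come from the inequalities below. The notation $\lesssim$ and the letter $C$ refer to constants of this kind.

An \emph{estimator} of a number is a random variable with that mean. Products are always estimated with independent factors. We use two standard tools.
\begin{itemize}
\item[T1)] \emph{Poisson thinning} (see \cite{BR}). Let $Z\in[0,b]$. Draw a Poisson number, with mean $b$, of copies of $Z$, and mark each with probability $Z/b$. The event that none is marked has probability $e^{-\E Z}$.
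\item[T2)] \emph{The linear Bernoulli factory} \cite{Hu}. Let $c>1$ and $\varepsilon\in(0,1)$ be given. From independent coins with unknown success probability $\pi\le(1-\varepsilon)/c$, one can produce a coin with success probability $c\pi$, using at most $9.5c/\varepsilon$ coins on average.
\end{itemize}

\subsection{Refining inside the window of uncertainty}\label{window}
Suppose that a proposal must be accepted with probability
\begin{equation}\label{abstract}
\alpha=1-\int_t^\infty\E X_s\,\frac{ds}{s},\qquad\text{where }0\le X_s\le qs^{-q},
\end{equation}
and that generating $X_s$ requires a simulation at resolution $s$. We know that $1-t^{-q}\le\alpha\le1$. Draw $\xi$ uniformly from $(0,1)$, and accept at once if $\xi\ge t^{-q}$. Otherwise $\xi$ lies in the window of uncertainty. In that case we refine to $s=\xi^{-1/q}$, generate $X_s$, and reject with probability $X_ss^q/q$.

Since $s$ has law $qs^{-q}\,ds/s$ on $(1,\infty)$, the probability of acceptance is exactly $\alpha$. If $X_s$ costs $O(s^p)$ with $p<q$, the expected cost is finite.

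\subsection{An outline of the application to $\Phi^4_3$}
A dot denotes the derivative $t\partial_t$. Let $(\ph_t)_{t\ge1}$ be the continuous Gaussian process with independent increments such that $\ph_t$ has law $\mu_t$. Its Fourier coefficients are time-changed Brownian motions, and those with $|k|\le t/2$ do not change after time $t$.

For functionals $F,F'$ on $C(\T)$, write $DF$ and $D^2F$ for the derivatives in $\ph$. Put
\[
\Delta_AF=\iint A(x-y)D^2F(dx,dy),\qquad B_t(F,F')=\iint\dot C_t(x-y)DF(x)DF'(y)\,dx\,dy .
\]
The \emph{defect} of a family of potentials $Y_t$ is
\[
\cL Y_t=\dot Y_t+\tfrac12\Delta_{\dot C_t}Y_t-\tfrac12B_t(Y_t,Y_t).
\]
The potentials that we exponentiate will be $C^1$ in $t$ and smooth in $\ph$. They and their derivatives will grow at most linearly in $\ph$, locally uniformly in $t$. It\^o's formula in finite dimension then gives, for $s\le t$,
\begin{equation}\label{ito}
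\E[e^{-Y_t(\ph_t)}\mid\ph_s]=e^{-Y_s(\ph_s)}-\int_s^t\E\big[e^{-Y_\sigma(\ph_\sigma)}\cL Y_\sigma(\ph_\sigma)\mid\ph_s\big]\frac{d\sigma}{\sigma}.
\end{equation}

We look for a potential $U_t$ that meets three requirements.
\begin{itemize}
\item[R1)] Its defect has a nonnegative estimator, which is very small unless $\ph_t$ is much larger than its typical size $\sqrt t$.
\item[R2)] Its derivatives have estimators with bounds polynomial in $t$.
\item[R3)] At the cutoff it nearly agrees with $V_T$, up to a constant.
\end{itemize}
Requirement R2) lets us propose a field from $e^{-U_t}\mu_t$. By R3) and \eqref{ito}, the correction that leads to $\nu$ has the form of the integral in \eqref{abstract}. Requirement R1) then lets us carry out the acceptance test.

\section{The exact sampling scheme}

\subsection{The preconditioning step}
We construct $U_t$ for each cutoff $T\le\infty$ and for $1\le t\le T$. All bounds are uniform in $T$. The algorithm uses only $T=\infty$.

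\subsubsection{Random monomials}
A \emph{random monomial} for a polynomial functional $F$ is a random tuple $(c;x_1,\dots,x_l)$ such that
\[
F(\ph)=\E[c\,\ph(x_1)\cdots\ph(x_l)]\qquad\text{for all }\ph\in C(\T).
\]
We require that $l$ be bounded and that the tuple be generated at cost $O(1)$. We also require its law to be invariant under a common translation of the points. We say that $F$ has \emph{size $A$ at scale $t$} if it has a random monomial with $|c|\lesssim At^{-l/2}$.

A random monomial also estimates derivatives. For $DF(\ph)(x)$, choose an index $i$ uniformly, translate the points so that $x_i=x$, and return $lc\prod_{j\ne i}\ph(x_j)$. For $D^2F(\ph)(x,dy)$, choose an ordered pair of distinct indices in the same way.

\subsubsection{The perturbative potential}
Let $Q^1=\lambda\int\ph^4$. Define recursively
\[
P^n_t=e^{-\frac12\Delta_{C_t}}Q^n_t,\qquad S^n_t=\tfrac12e^{\frac12\Delta_{C_t}}\sum_{a+b=n}B_t(P^a_t,P^b_t).
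\]
The exponentials are finite sums, and $P^n$ is the Wick ordering of $Q^n$. Write $[F]_{\ge l}$ for the part of $F$ of degree at least $l$.

Only the quadratic part of $S^2$ needs special treatment. Put
\[
\Xi_s=144\lambda^2\dot C_sC_s^2,\qquad\kappa_s=\int_\T\Xi_s,\qquad\Sigma_t=\int_t^T(\Xi_s-\kappa_s\delta_0)*\Pi_t\,\frac{ds}{s},
\]
where $\Pi_t$ is the kernel with Fourier multiplier $\rho(|k|/2t)$. Then set
\begin{align*}
Q^2_t&=-\int_t^T[S^2_s]_{\ge4}\frac{ds}{s}+(r+48\lambda^2\gamma_t)\int\ph^2-\langle\ph,\Sigma_t*\ph\rangle,\\
Q^n_t&=-\int_t^T[S^n_s]_{\ge2}\frac{ds}{s},\qquad3\le n\le300,
\end{align*}
and $P_t=\sum_{n\le300}P^n_t$.

\begin{lemma}\label{pert}
The functionals $P^n_t$ and $\dot P^n_t$ have degree at most $2n+2$ and size $t^{3-0.9n}$ at scale $t$. For every $\ph\in C(\T)$,
\begin{equation}\label{polydefect}
\cL P_t(\ph)=\langle\ph,J_t*\ph\rangle-e_t+W_t(\ph),
\end{equation}
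where the three terms have the following properties.
\begin{itemize}
\item[1)] $J_t$ is an even measure whose Fourier coefficients vanish for $|k|\le t$. It can be generated at cost $O(1)$ as $\E[\omega\delta_z]$, with $|\omega|\lesssim1$.
\item[2)] $e_t$ does not depend on $\ph$, and has an estimator bounded by $Ct^{1.2}$.
\item[3)] $W_t$ is a sum of terms of degree at most $2n+2$ and size $t^{3-0.9n}$, with $300<n\le600$.
\end{itemize}
If $T<\infty$, then $P_T-V_T$ is constant. As $T\to\infty$ with $t$ fixed, $e_t$ and $P_t$ converge to their values for $T=\infty$, the latter uniformly on bounded subsets of $C(\T)$.
\end{lemma}

\subsubsection{The saturated potential}
The polynomial defect \eqref{polydefect} has no fixed sign and is large on large fields. To correct this, let $K=6000$ and
\[
\theta(u)=u(1+u^K)^{-1/K},\qquad G(u)=u\,\theta(u)^3 .
\]
Thus $|\theta|\le1$, and $G$ is close to $u^4$ near the origin and grows linearly at infinity. At scale $t$ put
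\[
L=t^{0.6},\qquad u=\ph/L,\qquad\chi=L\theta(u),\qquad\widetilde P_t(\ph)=P_t(\ph)-\lambda\int\ph^4 .
\]
Our potential is
\begin{equation}\label{U}
U_t(\ph)=\lambda L^4\int_\T G(u)+\widetilde P_t(\chi)+\int_1^t(e_s+C_0s^{-200})\frac{ds}{s}.
\end{equation}
Write $H_t=\cL U_t$.

\begin{lemma}\label{pot}
There are constants $C_0$ and $t_0$ such that the following hold for $t_0\le t\le T$.
\begin{itemize}
\item[1)] For $\ph\in E_t$ and $x\in\T$, one can generate $\hat h_t(\ph,x)$ such that
\[
\int_\T\E\hat h_t(\ph,x)\,dx=H_t(\ph),\qquad0\le\hat h_t(\ph,x)\lesssim t^{-200}\cosh\big(\ph(x)/\sqrt t\big).
\]
\item[2)] For $\ph\in C(\T)$, the derivative $DU_t(\ph)(x)$ has an estimator bounded by $Ct^{1.8}$. Both $U_t(\ph)$ and $\dot U_t(\ph)$ have estimators with values in $[-Ct^3,\,Ct^3(1+\|\ph\|_\infty)]$.
\item[3)] If $T<\infty$, there is a number $b_T$ such that
\[
-CT^{-200}\le V_T(\ph)-U_T(\ph)-b_T\le CT^{-200}\int_\T\cosh(\ph/\sqrt T).
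\]
\end{itemize}
Each estimator uses $O(1)$ operations and $O(1)$ values of $\ph$.
\end{lemma}

Both lemmas are proved in the Appendix. Their constants do not change when $t_0$ is increased, which we shall do twice.

\subsection{The conditional acceptance probability}
Define $w_{s,t}=\exp\{U_s(\ph_s)-U_t(\ph_t)\}$. Since $H\ge0$, identity \eqref{ito} shows that $t\mapsto w_{s,t}$ is a supermartingale. A tilted version will control the hyperbolic cosine in Lemma \ref{pot}.

\begin{lemma}\label{tilt}
There is a constant $C_1$ with the following property. For $t_0\le t\le T$, $x\in\T$ and $\vartheta=\pm t^{-1/2}$, the potential
\begin{equation}\label{Y}
Y_\sigma(\ph)=U_\sigma(\ph)-\vartheta\ph(x)+C_1\sqrt{\sigma/t},\qquad t_0\le\sigma\le t,
\end{equation}
satisfies $\cL Y_\sigma\ge0$ on $E_\sigma$. Consequently, for $t_0\le s\le t$,
\begin{equation}\label{cosh}
\E\big[w_{s,t}\cosh(\ph_t(x)/\sqrt t)\mid\ph_s\big]\le e^{C_1}\cosh(\ph_s(x)/\sqrt t).
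\end{equation}
\end{lemma}

\begin{proof}
We have
\[
\cL Y_\sigma=H_\sigma+\tfrac12C_1\sqrt{\sigma/t}+\vartheta(\dot C_\sigma*DU_\sigma)(x)-\tfrac12\vartheta^2\dot C_\sigma(0).
\]
Lemma \ref{ker} in the Appendix gives $\|\dot C_\sigma\|_{L^1}\lesssim\sigma^{-2}$ and $\dot C_\sigma(0)\lesssim\sigma$. The last two terms are therefore $O(t^{-1/2})$ and $O(\sigma/t)$. Both are $O(\sqrt{\sigma/t})$, so a large $C_1$ suffices. Apply \eqref{ito} and average over the sign of $\vartheta$ to obtain \eqref{cosh}.
\end{proof}

For $T=\infty$ and $\ph\in E_t$, define
\begin{equation}\label{alpha}
\alpha_t(\ph)=\lim_{s\to\infty}\E[w_{t,s}\mid\ph_t=\ph]=1-\int_t^\infty\E[w_{t,s}H_s(\ph_s)\mid\ph_t=\ph]\frac{ds}{s}.
\end{equation}
Then $0\le\alpha_t\le1$, and dominated convergence gives
\begin{equation}\label{harm}
\alpha_t(\ph)=\E[w_{t,s}\,\alpha_s(\ph_s)\mid\ph_t=\ph],\qquad s\ge t.
\end{equation}
In particular, $\mathcal Z=\E[e^{-U_t(\ph_t)}\alpha_t(\ph_t)]$ does not depend on $t$.

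If $\|\ph\|_\infty\le\sqrt{t_0}$, then Lemma \ref{pot} and \eqref{cosh} give $\alpha_{t_0}(\ph)\ge1-Ct_0^{-200}$. We take $t_0$ large enough that this is positive. Then $\mathcal Z>0$, because $\mu_{t_0}$ charges every neighborhood of $0$.

By Lemma \ref{pot}, $U_{t_0}$ is bounded below. Hence \eqref{cosh} also yields
\begin{equation}\label{moment}
\E\big[e^{-U_t(\ph_t)}\cosh(\ph_t(x)/\sqrt t)\big]\le C,\qquad t_0\le t\le T\le\infty,
\end{equation}
where $C$ depends on $t_0$ but not on $t$, $T$ or $x$.

\begin{lemma}\label{limit}
The measures $\nu_T$ converge weakly in $H^{-s}$ for every $s>1/2$. For $t\ge t_0$, the coefficients with $|k|\le t/2$ have the same law under the limit $\nu$ as under
\[
\bar\nu_t=\mathcal Z^{-1}e^{-U_t}\alpha_t\,\mu_t\qquad(T=\infty).
\]
\end{lemma}

\begin{proof}
We display the cutoff as a superscript. Let $F$ be a measurable function of the coefficients with $|k|\le t/2$, with $|F|\le1$. These coefficients are constant after time $t$. For finite $S\in[t,T]$, put $I(S,T)=\E[Fe^{-U^T_S(\ph_S)}]$.

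By \eqref{ito}, part 1) of Lemma \ref{pot} and \eqref{moment},
\[
|I(S,T)-I(S',T)|\lesssim S^{-200}\qquad\text{for }S\le S'\le T.
\]
By part 3) of Lemma \ref{pot} and \eqref{moment},
\[
\big|e^{b_T}\E[Fe^{-V_T(\ph_T)}]-I(T,T)\big|\lesssim T^{-200}.
\]
For fixed $S$, Lemma \ref{pert} and the bound $|\chi|\le L$ show that $U^T_S\to U^\infty_S$ uniformly. So $I(S,T)\to I(S,\infty)$. Letting $T\to\infty$ and then $S\to\infty$, we get
\[
e^{b_T}\E[Fe^{-V_T(\ph_T)}]\longrightarrow\E[Fe^{-U^\infty_t(\ph_t)}\alpha_t(\ph_t)].
\]
For $F=1$ the limit is $\mathcal Z>0$. Dividing proves convergence of the finite-dimensional marginals to those of $\bar\nu_t$.

For tightness, part 3) of Lemma \ref{pot}, the supermartingale property and \eqref{moment} give
\[
e^{b_T}\E\big[e^{-V_T(\ph_T)}\|\ph_t\|_{L^2}^2\big]\lesssim t,\qquad t_0\le t\le T.
\]
Hence $\sum_{|k|\le t/2}\E_{\nu_T}|\hat\ph(k)|^2\lesssim t$ for all $t\ge t_0$, uniformly in large $T$. Summing over dyadic shells bounds the second moment in $H^{-s'}$ for each $s'>1/2$. Since $H^{-s'}$ embeds compactly in $H^{-s}$ for $s'<s$, the family is tight.
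\end{proof}

From now on $T=\infty$.

\subsection{Refining a proposal}
A direct rejection step from $\mu_t$ to $e^{-U_t}\mu_t$ would be too expensive. We move through the scales in many short steps instead.

\begin{lemma}\label{adv}
Let $t_0\le s<t$ and $\ph\in E_s$. Let $Y$ be either $U$ or the potential \eqref{Y}. There is a procedure \textsc{Advance}$(Y,s,t,\ph)$ that either fails or returns $\psi\in E_t$. For measurable $A\subset E_t$,
\[
\mathbb P(\text{it returns }\psi\in A)=e^{-1/t}\,\E\big[e^{Y_s(\ph)-Y_t(\ph_t)};\ \ph_t\in A\mid\ph_s=\ph\big].
\]
Its expected cost is $O(t^{43}(1+\|\ph\|_\infty))$.
\end{lemma}

\begin{proof}
Let $n=\dim E_t\lesssim t^3$, and let $f_1,\dots,f_n$ be the real orthonormal Fourier basis. Write $\|\ph\|_*=\sqrt2\sum_j|\langle\ph,f_j\rangle|$, so that $\|\ph\|_\infty\le\|\ph\|_*\lesssim t^3\|\ph\|_\infty$. Divide $[\log s,\log t]$ into $N=\lceil C't^{13}\rceil$ equal steps, where $C'$ is a large constant. Each has length $h\le t^{-12}/C'$.

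\emph{One trial.} Consider a step from $\sigma$ to $\sigma'$, and denote the current state again by $\ph$. The Gaussian increment is $\zeta=\sum_j\sqrt{v_j}\,g_jf_j$, with $g$ standard normal in $\R^n$ and known variances $v_j\lesssim h$. Thus $\|\zeta\|_*\lesssim\sqrt{hn}\,|g|$. Put
\[
d(g)=Y_{\sigma'}(\ph+\zeta)-Y_\sigma(\ph)=\int_\sigma^{\sigma'}\dot Y_\tau(\ph)\frac{d\tau}{\tau}+\int_0^1\langle DY_{\sigma'}(\ph+a\zeta),\zeta\rangle\,da .
\]
The two explicit terms in \eqref{Y} are evaluated exactly. For the rest, sample the integration variables and use part 2) of Lemma \ref{pot}. If $C'$ is large, this gives an estimator $\hat d$ of $d(g)$ with
\[
-1-|g|/\sqrt n\le\hat d\le1+\|\ph\|_*+|g|/\sqrt n .
\]

A trial proposes $g$ from $N(0,(1+1/n)I)$. The ratio of the standard normal density to the proposal density is
\[
\Lambda(g)=(1+1/n)^{n/2}e^{-|g|^2/(2n+2)}.
\]
Since $|g|/\sqrt n-|g|^2/(2n+2)\le1$, the variable $Z=\hat d+3-\log\Lambda(g)$ lies in $[0,b]$, where $b=4+\|\ph\|_*+|g|+|g|^2$. Using T1), we declare the trial a success with probability $e^{-3}\Lambda(g)e^{-d(g)}$.

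\emph{One step.} Since $\cL Y\ge0$, identity \eqref{ito} shows that a trial succeeds with probability $\pi\le e^{-3}$. Apply T2) with $c=e^{3-1/(tN)}$ and $\varepsilon=1/(2tN)$. If the resulting coin shows failure, the procedure fails. Otherwise, run fresh trials until one succeeds, and add its increment to the state.

The subprobability law of the retained $g$ is $e^{-1/(tN)}e^{-d(g)}$ times the standard normal law. Composing the $N$ steps gives the stated formula.

\emph{Cost.} The factory uses $O(tN)$ trials on average. The subsequent search uses $c\pi/\pi=c$ trials on average. Evaluating a field at one point costs $O(t^3)$, so a trial has expected cost $O(t^3(t^3+\|\ph\|_*))$.

The law of the retained $g$ is at most $e^3$ times the proposal law. Each step therefore adds $O(1)$ to the expected norm $\|\cdot\|_*$ of the state, counted as zero after a failure. By Wald's identity, the total expected cost is at most a constant times
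\[
N\cdot tN\cdot t^3\cdot(N+t^3\|\ph\|_\infty)\lesssim t^{43}(1+\|\ph\|_\infty),
\]
where $\ph$ is now the initial state.
\end{proof}

\subsection{The accept / reject step}
Let $\mathcal G_t$ be a cubic grid in $\T$ with spacing at most $1/(2t)$ and $O(t^3)$ points. Bernstein's inequality gives $\|\ph\|_\infty\le2\max_{\mathcal G_t}|\ph|$ for $\ph\in E_t$. Call $\ph\in E_t$ \emph{moderate at scale $t$} if
\[
\max_{\mathcal G_t}|\ph|\le50\sqrt t\log t .
\]
This can be tested at cost $O(t^6)$. The function $y\mapsto(1+y)e^{-y/\sqrt t}$ decreases for $y\ge\sqrt t$. It follows that
\begin{equation}\label{large}
(1+\|\ph\|_\infty)\,\mathbf 1\{\ph\text{ is not moderate}\}\lesssim t^{-49}\sum_{x\in\mathcal G_t}\cosh(\ph(x)/\sqrt t).
\end{equation}

Suppose that $\ph$ is moderate at scale $t$, and let $s>t$. We generate $X_s$ as follows. Draw $x$ uniformly from $\T$, and draw $\vartheta=\pm s^{-1/2}$ with a fair sign. Let $Y$ be the potential \eqref{Y} with final scale $s$, and run \textsc{Advance}$(Y,t,s,\ph)$. If it fails, put $X_s=0$. If it returns $\psi$, put
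\begin{equation}\label{X}
X_s=\exp\Big\{\frac1s+\vartheta\ph(x)+C_1\big(1-\sqrt{t/s}\big)\Big\}\frac{\hat h_s(\psi,x)}{\cosh(\psi(x)/\sqrt s)} .
\end{equation}
By Lemma \ref{adv}, the exponential factor converts the law of $\psi$ into the Gaussian law weighted by $w_{t,s}e^{\vartheta\ph_s(x)}$. Averaging over the sign cancels the hyperbolic cosine. Therefore
\[
\E X_s=\E[w_{t,s}H_s(\ph_s)\mid\ph_t=\ph].
\]
Moderateness gives $e^{\vartheta\ph(x)}\le t^{100}$, so $0\le X_s\le Cs^{-100}$. We increase $t_0$ so that $X_s\le50s^{-50}$. Now \eqref{alpha} has the form \eqref{abstract} with $q=50$.

Algorithm \ref{decide} refines the proposal until it is moderate, and then applies the test of Section \ref{window}. The rejection with probability $1-e^{-1/t}$ makes the total loss from the factors $e^{-1/t}$ in Lemma \ref{adv} independent of the number of refinements.

\begin{algorithm}[h]
\caption{Acceptance test for a proposal $\ph\in E_t$}\label{decide}
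\begin{algorithmic}
\Procedure{Decide}{$t,\ph$}
\While{$\ph$ is not moderate at scale $t$}
\State $\ph\gets\textsc{Advance}(U,t,2t,\ph)$; if this fails, \textbf{return} reject
\State $t\gets2t$
\EndWhile
\State With probability $1-e^{-1/t}$, \textbf{return} reject
\State Draw $\xi$ uniformly from $(0,1)$; if $\xi\ge t^{-50}$, \textbf{return} accept
\State Set $s=\xi^{-1/50}$ and generate $X_s$ as in \eqref{X}
\State \textbf{return} reject with probability $X_ss^{50}/50$, and accept otherwise
\EndProcedure
\end{algorithmic}
\end{algorithm}

\begin{lemma}\label{dec}
\textsc{Decide}$(t,\ph)$ terminates almost surely, and accepts with probability $e^{-1/t}\alpha_t(\ph)$.
\end{lemma}

\begin{proof}
For moderate $\ph$ this follows from Section \ref{window}. Put $p_t=e^{-1/t}\alpha_t$. By \eqref{harm},
\[
p_t(\ph)=e^{-1/(2t)}\,\E[w_{t,2t}\,p_{2t}(\ph_{2t})\mid\ph_t=\ph].
\]
By Lemma \ref{adv}, this is the recursion performed by one pass through the loop. The acceptance probability therefore differs from $p_t(\ph)$ by at most the probability of making more than $j$ passes, for every $j$. By \eqref{cosh} and \eqref{large}, that probability is $O((2^jt)^{-46})$ for fixed $\ph$. Let $j\to\infty$.
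\end{proof}

The complete sampler is Algorithm \ref{sample}. In it, $C_2$ is a constant that makes the estimator of $U_{t_0}+C_2$ nonnegative, so that T1) applies. The call to \textsc{Decide} works on a copy of the proposal.

\begin{algorithm}[h]
\caption{Exact sampling of the coefficients with $|k|\le R$}\label{sample}
\begin{algorithmic}
\Procedure{Sample}{$R$}
\State Set $t_1=2\max(t_0,R)$
\Repeat
\State Draw $\ph$ from $\mu_{t_0}$; keep it with probability $e^{-U_{t_0}(\ph)-C_2}$, or else restart
\State $\ph\gets\textsc{Advance}(U,t_0,t_1,\ph)$; if this fails, restart
\Until{\textsc{Decide}$(t_1,\ph)$ accepts}
\State Store $(t_1,\ph)$ and \textbf{return} $(\hat\ph(k))_{|k|\le R}$
\EndProcedure
\end{algorithmic}
\end{algorithm}

By Lemmas \ref{adv} and \ref{dec}, one attempt produces an accepted field with subprobability law
\begin{equation}\label{out}
e^{-C_2-2/t_1}\,e^{-U_{t_1}}\alpha_{t_1}\,\mu_{t_1}=e^{-C_2-2/t_1}\,\mathcal Z\,\bar\nu_{t_1}.
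\end{equation}
So the stored field has law $\bar\nu_{t_1}$, and the output is exact by Lemma \ref{limit}.

To continue the run, let $t_2=2\max(t_0,R')$. If $t_2=t_1$, the new coefficients are already stored. Otherwise, starting each time from the stored field $\ph$, repeat \textsc{Advance}$(U,t_1,t_2,\ph)$ followed by \textsc{Decide} at scale $t_2$, until a field is accepted.

By \eqref{harm}, each such attempt succeeds with probability $e^{-2/t_2}\alpha_{t_1}(\ph)$, which is almost surely positive. The accepted field has the Gaussian transition law weighted by $w_{t_1,t_2}\alpha_{t_2}/\alpha_{t_1}(\ph)$. Its unconditional law is therefore $\bar\nu_{t_2}$. The coefficients already returned are unchanged, since their Gaussian increments vanish after $t_1$. This proves the exactness claims of Theorem \ref{main}.

\section{A note on computational complexity}

We now prove the cost bounds. Consider one attempt in Algorithm \ref{sample}. The draw at scale $t_0$ has bounded expected cost. By Lemma \ref{adv}, the move to $t_1$ has expected cost $O(t_1^{43})$.

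At each scale $t=2^jt_1$ visited by the loop in \textsc{Decide}, the subprobability law of the state is at most $Ce^{-U_t}\mu_t$. By \eqref{moment} and \eqref{large},
\begin{equation}\label{largecost}
\E\big[e^{-U_t(\ph_t)}(1+\|\ph_t\|_\infty);\ \ph_t\text{ is not moderate}\big]\lesssim t^{-46}.
\end{equation}
The pass from $t$ to $2t$, including the next test of moderateness, thus contributes $O(t^{43-46})$ to the expected cost. These contributions are summable over $j$. The first test costs $O(t_1^6)$.

When the loop ends at a scale $t$, the state is moderate, so $\|\ph\|_\infty\lesssim t$. The expected cost of the final refinement is then at most a constant times
\[
\int_t^\infty t\,s^{43}\,s^{-50}\,\frac{ds}{s}\lesssim1 .
\]
Hence one attempt has expected cost $O(t_1^{43})$. By \eqref{out}, it succeeds with probability at least $e^{-C_2-2}\mathcal Z$. Wald's identity proves part 1) of Theorem \ref{main}.

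For part 2), let $c(\ph)$ be the expected cost of one attempt started from the stored field $\ph$. The expected cost of the continuation is
\[
\int\frac{c(\ph)}{e^{-2/t_2}\alpha_{t_1}(\ph)}\,\bar\nu_{t_1}(d\ph)\le\frac{e^2}{\mathcal Z}\,\E\big[e^{-U_{t_1}(\ph_{t_1})}c(\ph_{t_1})\big].
\]
Splitting into moderate and non-moderate fields, and using \eqref{moment} and \eqref{largecost}, gives $\E[e^{-U_{t_1}}(1+\|\ph_{t_1}\|_\infty)]\lesssim t_1$. So \textsc{Advance} contributes $O(t_2^{43}t_1)$ to the right side. The law of the field passed to \textsc{Decide}, weighted as on the right side, is at most $e^{-U_{t_2}}\mu_{t_2}$. The previous estimates therefore bound its contribution by $O(t_2^6)$. The total is $O(t_2^{44})$, and Theorem \ref{main} is proved. \hfill$\Box$

\section{Conclusions}

A sample of the continuum $\Phi^4_3$ field can be revealed exactly, to any requested resolution, in polynomial expected time. The expected cost is finite because two exponents separate. Higher orders of perturbation theory shrink the window of uncertainty by higher powers of the scale. They change only the constant in the cost of a refinement, because each order is evaluated by a random monomial.

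We do not treat the infinite-volume limit, or a model of computation with finitely many random bits. The exponent $44$ reflects crude choices, chiefly that each refinement generates the field on the whole torus. The estimator $\hat h_t$ uses only finitely many values of the field. A refinement that generated just those values might be far cheaper, and would be a natural first step toward infinite volume.

\appendix
\section*{Appendix}

We first record the kernel estimates and the rules for random monomials. We then prove Lemmas \ref{pert} and \ref{pot}.

\begin{lemma}\label{ker}
All of the following can be done at cost $O(1)$, uniformly in $t\ge1$.
\begin{itemize}
\item[1)] $C_t(x)$ and $\dot C_t(x)$ have estimators bounded by $Ct$.
\item[2)] Each of the kernels $\dot C_t$, $\Pi_t$, $\dot\Pi_t$, $\partial_j\Pi_t$, $\partial_j\dot\Pi_t$ can be written as a measure $\E[\omega\delta_z]$, with $z\in\R^3$ read modulo $\Z^3$ and $|\omega|(1+t|z|)\lesssim A$. Here $A=t^{-2},1,1,t,t$, respectively.
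\item[3)] Finite sums, extraction of homogeneous parts, and the operators $\Delta_{C_t}$ and $\Delta_{\dot C_t}$ preserve size at scale $t$.
\item[4)] If $F$ and $F'$ have sizes $A$ and $A'$ at scale $t$, then $B_t(F,F')$ has size $AA't^{-3}$.
\item[5)] Suppose that $F_s$ has size $s^a$ at scale $s$, and contains only degrees $l\ge2a+1$. Then $\int_t^TF_s\,ds/s$ has size $t^a$ at scale $t$.
\end{itemize}
\end{lemma}

\begin{proof}
1) The Fourier series of $\dot C_t$ has $O(t^3)$ terms, each $O(t^{-2})$. Choose a frequency uniformly from the lattice points in $[-t,t]^3$. For $C_t=m^{-2}+\int_1^t\dot C_s\,ds/s$, first choose $s$ uniformly from $[1,t]$.

2) Each kernel has a multiplier of the form $Aa(k/t)$. Here $a$ is supported in $|p|\le2$, and its derivatives through order six are bounded uniformly in $t$. By Poisson summation, the kernel is the image of $A\check a(y)\,dy$ under $y\mapsto y/t$ modulo $\Z^3$, where
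\[
\check a(y)=(2\pi)^{-3}(1+|y|^2)^{-3}\int e^{ip\cdot y}(1-\Delta_p)^3a(p)\,dp .
\]
Draw $y$ with density $\pi^{-2}(1+|y|^2)^{-2}$; this is a standard normal vector divided by the modulus of an independent standard normal variable. Draw $p$ uniformly from $[-2,2]^3$ and put $z=y/t$. The real part of the resulting importance weight is $O(A(1+|y|^2)^{-1})$.

3) For a sum, choose a summand at random. For a homogeneous part, set $c=0$ when the degree is wrong. For $\Delta$, choose an ordered pair of indices, delete the two points, and multiply by $l(l-1)$ and by the estimator from 1). The degree falls by two and the coefficient gains a factor $O(t)$.

4) Draw monomials for $F$ and $F'$, and choose one point in each. Draw $(\omega,z)$ for $\dot C_t$. Translate the second monomial so that the chosen points differ by $z$, and delete these two points. The new coefficient is $ll'cc'\omega$, and the new degree is $l+l'-2$.

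5) Draw $s>t$ with law $\frac12(t/s)^{1/2}ds/s$, and multiply the coefficient for $F_s$ by $2(s/t)^{1/2}\mathbf 1\{s\le T\}$. The result is bounded by $Cs^{a-l/2}(s/t)^{1/2}\le Ct^{a-l/2}$.
\end{proof}

\subsection*{Proof of Lemma \ref{pert}}
The functionals $Q^1$, $P^1_t$ and $\dot P^1_t$ have size $t^2$. All degrees that occur are even. Wick's formula gives
\[
S^2_t=8\lambda^2\iint\dot C_t\big(\ph_x^3\ph_y^3+9C_t\ph_x^2\ph_y^2+18C_t^2\ph_x\ph_y+6C_t^3\big)\,dx\,dy,
\]
where $\ph_x=\ph(x)$ and the kernels are evaluated at $x-y$. Its quadratic part is $\langle\ph,\Xi_t*\ph\rangle$. Also $48\lambda^2\dot\gamma_t=\kappa_t$.

By parts 1) and 2) of Lemma \ref{ker}, $\Xi_s=\E[\omega\delta_z]$ with $|\omega|(1+s|z|)\lesssim1$. So $\gamma_t$ has an estimator bounded by $C(1+\log t)$. With $a$ uniform on $[0,1]$,
\[
(\Xi_s-\kappa_s\delta_0)*\Pi_t=\E\big[\omega\,(\Pi_t(\cdot-z)-\Pi_t)\big]=-\E\big[\omega\,z\cdot\nabla\Pi_t(\cdot-az)\big].
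\]
By part 2), this measure can be generated with weight $O(t/s)$. The same holds with $\dot\Pi_t$ in place of $\Pi_t$. Sampling $s$ as in part 5), we generate $\Sigma_t$ with weight $O(1)$.

Differentiating the quadratic part of $Q^2_t$ gives $\langle\ph,(\Xi_t+J_t)*\ph\rangle$, where
\[
J_t=(\Xi_t-\kappa_t\delta_0)*(\Pi_t-\delta_0)-\int_t^T(\Xi_s-\kappa_s\delta_0)*\dot\Pi_t\,\frac{ds}{s}.
\]
This measure is even, and can be generated with weight $O(1)$. Its Fourier coefficients vanish for $|k|\le t$, because those of $\Pi_t-\delta_0$ and $\dot\Pi_t$ do.

We now argue by induction on $n$. If the size and degree bounds hold at lower orders, parts 3) and 4) show that $S^n_s$ has size $s^{3-0.9n}$ and degree at most $2n+2$. Part 5) applies to $[S^2_s]_{\ge4}$ with $a=1.2$. It applies to $[S^n_s]_{\ge2}$ for $n\ge3$, since then $a\le0.3$. The quadratic part of $Q^2_t$ has size $t(1+\log t)\lesssim t^{1.2}$. This proves the bounds for $Q^n_t$ and $P^n_t$.

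The same induction shows that the kernels of $Q^n_t$, as finite measures, are $C^1$ in $t$ in total variation. For $n\ge2$,
\[
\dot Q^n_t=[S^n_t]_{\ge2}+\mathbf 1\{n=2\}\langle\ph,J_t*\ph\rangle,\qquad\dot P^n_t+\tfrac12\Delta_{\dot C_t}P^n_t=e^{-\frac12\Delta_{C_t}}\dot Q^n_t .
\]
The second identity also holds for $n=1$, with $\dot Q^1=0$. These formulas give the bound on $\dot P^n_t$.

Let $e_t$ be the constant term of $\sum_{n=2}^{300}S^n_t$. It has size $t^{1.2}$. Wick ordering leaves $\langle\ph,J_t*\ph\rangle$ unchanged, since $J_t*C_t=0$. Summing over $n$ yields \eqref{polydefect} with
\[
W_t=-\tfrac12\sum_{a,b\le300,\ a+b>300}B_t(P^a_t,P^b_t).
\]
Part 4) gives the bounds on $W_t$.

At $t=T$ the integrals vanish, so $\sum_nQ^n_T=\int(\lambda\ph^4+(r+48\lambda^2\gamma_T)\ph^2)$. Its Wick ordering is $V_T$ plus a constant.

Finally, generate the monomials for finite $T$ and for $T=\infty$ with the same random numbers. They agree unless one of the finitely many scales drawn exceeds $T$. Their coefficients are uniformly bounded for fixed $t$. Dominated convergence gives the last assertion. \hfill$\Box$

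\subsection*{Proof of Lemma \ref{pot}}
Define
\[
\Gamma(u)=4G(u)-uG'(u)=\frac{3u^{K+4}}{(1+u^K)^{1+3/K}},\qquad\ell(u)=\min(|u|^{K-1},|u|).
\]
Then $\Gamma(u)$ is bounded above and below by constant multiples of $\min(|u|^{K+4},|u|)$. The functions $\theta$, $\theta'$, $u\theta'$ and $G'$ are bounded. Since $\theta'=(1+u^K)^{-1-1/K}$, inspection near zero and near infinity gives
\begin{equation}\label{dev}
|\theta-u|+|\theta-u\theta'|+|\theta'-1|+|\theta''|+|G'-4\theta^3|+|G''-12\theta^2|\lesssim\ell(u).
\end{equation}
At fixed $\ph$ we have
\[
t\partial_t\big(L^4G(u)\big)=0.6\,L^4\Gamma(u),\qquad\dot\chi=0.6\,L(\theta-u\theta').
\]

A monomial of degree at most $2n+2$ and size $t^{3-0.9n}$ satisfies $|c|L^l\lesssim t^{3.2-0.7n}$. For $n\ge2$ this is at most $t^{1.8}$. The first-order part of $\widetilde P_t$ is $-6\lambda C_t(0)\int\ph^2+3\lambda C_t(0)^2$, for which $|c|L^l\lesssim t^{2.2}$. Since $|\chi|\le L$, we obtain estimators at the field $\chi$ with the following bounds:
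\begin{equation}\label{amp}
\widetilde P_t,\ \dot P_t:\ Ct^{2.2};\qquad D\widetilde P_t:\ Ct^{1.6};\qquad D^2\widetilde P_t:\ Ct;\qquad W_t:\ Ct^{-200}.
\end{equation}
Below, $P$, $\widetilde P$ and their derivatives are evaluated at $\chi$, and $u_x=\ph(x)/L$.

\emph{Part 2).} The chain rule gives
\begin{align*}
DU_t(x)&=\lambda L^3G'(u_x)+\theta'(u_x)D\widetilde P(x),\\
\dot U_t&=0.6\lambda L^4\int\Gamma(u)+\dot P+\int\dot\chi\,D\widetilde P+e_t+C_0t^{-200}.
\end{align*}
Both $L^4G(u)$ and $L^4\Gamma(u)$ lie between $0$ and $CL^3|\ph|$. Sample the integration variables in these formulas and in \eqref{U}. The claims then follow from \eqref{amp} and $L^3=t^{1.8}$.

\emph{Part 1).} Write $DU_t(x)=DP(x)+\beta(x)$, where
\[
\beta(x)=\lambda L^3(G'-4\theta^3)(u_x)+(\theta'(u_x)-1)D\widetilde P(x).
\]
This has an estimator bounded by $Ct^{1.8}\min(1,\ell(u_x))$. The second derivative is
\[
D^2U_t(dx,dy)=\theta'(u_x)\theta'(u_y)D^2\widetilde P(dx,dy)+\big(\lambda L^2G''(u_x)+L^{-1}\theta''(u_x)D\widetilde P(x)\big)\delta_x(dy)\,dx .
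\]
Compare $\cL U_t(\ph)$ with $(\cL P_t)(\chi)$, and use \eqref{polydefect} at $\chi$. For $\ph\in E_t$ the result is
\begin{equation}\label{H}
H_t(\ph)=\int_\T\Big(0.6\lambda L^4\Gamma(u_x)+\sum_{i=1}^5\mathcal E_i(x)\Big)dx+W_t(\chi)+C_0t^{-200},
\end{equation}
where
\begin{align*}
\mathcal E_1(x)&=\dot\chi(x)\,D\widetilde P(x),\\
\mathcal E_2(x)&=\tfrac12\dot C_t(0)\big(\lambda L^2(G''-12\theta^2)(u_x)+L^{-1}\theta''(u_x)D\widetilde P(x)\big),\\
\mathcal E_3(x)&=\tfrac12(\theta'(u_x)-1)\int\dot C_t(x-y)(\theta'(u_y)+1)\,D^2\widetilde P(x,dy),\\
\mathcal E_4(x)&=-\tfrac12\beta(x)\,\big(\dot C_t*(2DP+\beta)\big)(x),\\
\mathcal E_5(x)&=(\chi(x)-\ph(x))\,(J_t*\chi)(x).
\end{align*}
In $\mathcal E_3$ we replaced $\theta'(u_x)\theta'(u_y)-1$ by $(\theta'(u_x)-1)(\theta'(u_y)+1)$. The difference is antisymmetric in $x,y$ and integrates to zero. In $\mathcal E_5$ we used that $J_t$ is even and $J_t*\ph=0$. This is the only place where $\ph\in E_t$ is needed.

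Each $\mathcal E_i(x)$ contains a factor controlled by \eqref{dev} at the point $x$ itself. By \eqref{amp} and Lemmas \ref{pert} and \ref{ker}, the five terms have estimators bounded by $C\ell(u_x)$ times
\[
t^{2.2},\qquad t^{2.2},\qquad t^{2},\qquad t^{1.6},\qquad t^{1.2},
\]
respectively. Define $\hat h_t(\ph,x)$ as the sum of $0.6\lambda L^4\Gamma(u_x)$, these five estimators, the estimator of $W_t(\chi)$, and $C_0t^{-200}$. By \eqref{H} it has the required mean. Moreover,
\[
\hat h_t(\ph,x)\ge0.6\lambda t^{2.4}\Gamma(u_x)-Ct^{2.2}\ell(u_x)+(C_0-C)t^{-200}.
\]

If $|u_x|\ge1$, the first term dominates the second once $t_0$ is large. If $|u_x|<1$, it does so unless $|u_x|^5\lesssim t^{-0.2}$. In that remaining case, the second term is $O(t^{2.2-0.04(K-1)})=O(t^{-200})$. A large $C_0$ therefore makes $\hat h_t$ nonnegative.

For the upper bound,
\[
\hat h_t(\ph,x)\lesssim t^{2.4}\big(|u_x|^{K+4}+|u_x|^{K-1}\big)+t^{-200}.
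\]
Substitute $u_x=t^{-0.1}\ph(x)/\sqrt t$, and use that every power of $|y|$ is bounded by a constant times $\cosh y$.

\emph{Part 3).} Let $t=T$. Since $P_T-V_T$ is constant, there is a number $b_T$ such that
\[
V_T(\ph)-U_T(\ph)-b_T=\int_\T\big(\lambda L^4(u^4-G(u))+a_TL^2(u^2-\theta(u)^2)\big).
\]
The first term in the integrand lies between positive constant multiples of $T^{2.4}\min(|u|^{K+4},u^4)$. Since $|a_T|\lesssim T$, the second is bounded in absolute value by $CT^{2.2}\min(|u|^{K+2},u^2)$. For $T\ge t_0$, the first dominates unless $|u|\lesssim T^{-0.1}$, and in that case the second is $O(T^{-200})$. This proves the lower bound. The upper bound follows from the same substitution as in part 1). \hfill$\Box$

\end{document}
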